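\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ha}{\frac12}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Internal waves in aquariums with arbitrary corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of forced internal waves in any bounded planar domain with Lipschitz, piecewise $C^3$ boundary, assuming only that the ray dynamics is Morse--Smale. Corners may be curved, reentrant, non-characteristic or subcritical, rays may graze the boundary, and the domain may have holes. This removes the geometric hypotheses from the evolution theorems of Dyatlov--Wang--Zworski and Li. We also find the sharp rate of convergence to the limiting profile. In a simply connected domain, we show that a single non-hyperbolic closed ray destroys the convergence.
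\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded, connected Lipschitz domain whose boundary is a finite union of closed $C^3$ arcs. Small oscillations of a stratified fluid in $\Omega$, forced at frequency $\lambda\in(0,1)$, are modeled by the Poincar\'e problem
\begin{equation}\label{eq:waves}
(\partial_t^2\Delta+\partial_{x_2}^2)u=f\cos\lambda t,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\qquad u|_{\partial\Omega}=0.
\end{equation}
Let $\Delta_\Omega:H^1_0\to H^{-1}$ be the Dirichlet Laplacian. The evolution is governed by $P=\partial_{x_2}^2\Delta_\Omega^{-1}$, which is self-adjoint on $H^{-1}(\Omega)$ with $0\le P\le1$; see \cite{Ra}. We write
\[
\cR(\omega):=\Delta_\Omega^{-1}(P-\omega^2)^{-1},\qquad \omega\in\mathbb C\setminus[-1,1].
\]

Dyatlov--Wang--Zworski \cite{DWZ}, for smooth domains, and Li \cite{Li}, for domains with corners, proved that $u(t)$ approaches a periodic profile up to a term of bounded energy. Besides a Morse--Smale condition on the rays, both require $\Omega$ to be \emph{$\lambda$-simple}, so that no characteristic line meets $\partial\Omega$ more than twice. In \cite{Li} the corners must also be straight, and must lie among four distinct points at which characteristic lines support $\Omega$. Curved and subcritical corners are left open there. In both papers $f\in C_c^\infty(\Omega)$, and the convergence is stated without a rate.

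We show that the dynamical condition alone is enough. For $0\le\sigma<\ha$, let $H^\sigma=H^\sigma(\Omega)$ be the space of restrictions of functions in $H^\sigma(\R^2)$, and let $H^{-\sigma}$ be its dual for the bilinear pairing $\langle u,f\rangle=\int_\Omega uf$.

\begin{theorem}\label{thm:evolution}
Let $\Omega$ be Morse--Smale with respect to $\lambda$ (Definition~\ref{def:MS}). There is $\beta_0\in(0,\ha]$ with the following property. If $0<\delta\le\beta_0$ and $f\in H^{-\ha+\delta}$ is real, then the solution of \eqref{eq:waves} satisfies
\[
u(t)=\Re(e^{i\lambda t}u_+)+r(t)+e(t),\qquad u_+:=\cR(\lambda-i0)f,
\]
where, for all $t\ge0$ and $0<\beta<\delta$,
\begin{equation}\label{eq:rate}
\|r(t)\|_{H^1_0}\le C,\qquad \|e(t)\|_{H^{\ha-\beta}}\le C_\beta(1+t)^{-\beta}.
\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{eq:growth}
\|\nabla u(t)\|_{L^2}^2=\frac t{2\lambda}\Im\langle u_+,f\rangle+O(t^{1-\delta}).
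\end{equation}
If $\Omega$ is strongly Morse--Smale, one can take $\beta_0=\ha$.
\end{theorem}

The domains of \cite{DWZ,Li} are strongly Morse--Smale. For them we thus obtain the rate $t^{-\beta}$ for every $f\in L^2$ and every $\beta\in(0,\ha)$. New cases include every triangle at all but at most three frequencies, and the trapezoid of the experiments at all subcritical frequencies; see \S\ref{sec:examples}.

\subsection{Assumptions on the domain}
Put $c=\lambda/\sqrt{1-\lambda^2}$. The characteristic lines are the level lines of
\[
s_\pm:=x_1\pm cx_2.
\]
A \emph{corner} is a point near which $\partial\Omega$ is not a $C^3$ curve. A \emph{tangency point} is any other boundary point whose tangent is characteristic.

\begin{definition}
The frequency $\lambda$ is \emph{nondegenerate} if no one-sided tangent at a corner is characteristic and the curvature is nonzero at every tangency point.
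\end{definition}

By Sard's theorem this holds on an open set of full measure. Assume it from now on. A \emph{$\pm$chord} is a component of $\Omega\cap\{s_\pm=\mathrm{const}\}$. Let $n_\pm(p)$ be the number of $\pm$chords ending at $p\in\partial\Omega$. If $s_\pm|_{\partial\Omega}$ is strictly monotone near $p$, then $n_\pm=1$. Otherwise it has a strict local extremum at $p$, and $n_\pm\in\{0,2\}$.

We call $p$ \emph{regular} if $n_+=n_-=1$, a \emph{sink} if $n_+=n_-=0$, and \emph{singular} otherwise. Sinks are the subcritical corners. There are finitely many singular points, and their types $(n_+,n_-)$ are, up to order, $(0,1)$, $(2,1)$ and $(2,2)$. A tangency point has type $(0,1)$ or $(2,1)$, and in the second case we call it \emph{grazing}. A corner may be regular.

A \emph{ray} is a maximal chain of chords joined at regular points. Following nearby rays once around a closed ray defines its \emph{return map}, an increasing local homeomorphism of $\partial\Omega$ fixing a reflection point.

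\begin{definition}\label{def:MS}
$\Omega$ is \emph{Morse--Smale} with respect to $\lambda$ if
\begin{enumerate}
\item $\lambda$ is nondegenerate;
\item there are finitely many closed rays, they contain no corner, and their return maps have derivative different from $1$ at the fixed point;
\item in each direction, every other ray ends at a singular point, converges to a sink, or spirals onto a closed ray;
\item no ray has singular points at both ends.
\end{enumerate}
It is \emph{strongly Morse--Smale} if, in addition, each ray together with its singular endpoints contains at most one corner or tangency point.
\end{definition}

\subsection{Spectral result}
Theorem~\ref{thm:evolution} follows from a limiting absorption principle in operator norm, with the same $\beta_0$.

\begin{theorem}\label{thm:spectral}
Let $\Omega$ be Morse--Smale with respect to $\lambda$. There is an open interval $J\ni\lambda$ such that, for $0<\beta\le\beta_0$,
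\begin{equation}\label{eq:LAP}
\|\partial_\omega\cR(\omega)\|_{H^{-\ha+\beta}\to H^{\ha-\beta}}\le C_\beta|\Im\omega|^{\beta-1},\qquad \Re\omega\in J,\quad0<|\Im\omega|\le1.
\end{equation}
Consequently the limits $\cR(\nu\pm i0)$, $\nu\in J$, exist in this norm and are $\beta$-H\"older in $\nu$, and the spectrum of $P$ in $\{\nu^2:\nu\in J\}$ is purely absolutely continuous.
\end{theorem}

The next theorem shows that the rate cannot be improved, and that condition (2) is close to necessary.

\begin{theorem}\label{thm:sharp}
\textup{(a)} Let $\Omega$ be Morse--Smale with respect to $\lambda$. Then $\Im\langle u_+,f\rangle>0$ for all $f\in L^2(\Omega;\R)$ outside a closed hyperplane. If there are no sinks, then for such $f$, any bounded measurable $r:[0,\infty)\to H^1_0$, and any $\beta\in(0,\ha]$,
\begin{equation}\label{eq:lower}
\limsup_{t\to\infty}\,t^\beta\|u(t)-\Re(e^{i\lambda t}u_+)-r(t)\|_{H^{\ha-\beta}}>0.
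\end{equation}

\textup{(b)} Let $\Omega$ be simply connected and $\lambda$ nondegenerate. Suppose there is a closed ray, possibly through corners, whose return map has one-sided derivatives $\mu_1,\mu_2$. Unless $\mu_1=\mu_2\ne1$, there is $f\in C_c^\infty(\Omega;\R)$ for which $u(t)$ is unbounded as a family of distributions on $\Omega$.
\end{theorem}

\begin{Remarks}
1. Both \cite{DWZ} and \cite{Li} also describe the wavefront set and conormal regularity of $u_+$. We do not extend that description.

2. Our $\beta_0$ is not explicit when $\Omega$ is not strongly Morse--Smale. We make no claim about the necessity of conditions (1) and (4).
\end{Remarks}

\subsection{Related works}
The closest results are \cite{DWZ,Li}, which are proved by reduction to the boundary. We use instead a differential inequality in the manner of Mourre \cite{Mo}. Mourre theory was applied to models of internal waves on closed surfaces by Colin de Verdi\`ere--Saint-Raymond \cite{CS} and by Colin de Verdi\`ere \cite{CdV}, who allowed Morse--Smale foliations with singular points. These papers also prove linear growth of energy for such models.

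Our conjugate operator is a vector field tangent to $\partial\Omega$. It is closely related to the complex deformation that J\'ez\'equel--Wang \cite{JW} construct from an escape function in analytic $\lambda$-simple domains. When a ray meets several corners we also use the hole-filling method of Widman \cite{Wi}. The geometry behind that step, annuli glued along linearizing charts, is suggested by the work of Buff--Goncharuk \cite{BG} on complex rotation numbers.

For certain domains with angular points, Troitskaya \cite{Tr} constructed a subspace on which $P$ is absolutely continuous. Ergodic ray dynamics is treated in \cite{CL}, and unbounded channels in \cite{LWW}.

\subsection{Organization of the paper}
We describe the rays in \S\ref{sec:dyn} and construct the vector field in \S\ref{sec:field}. Section~\ref{sec:est} contains the estimates at complex frequencies. Theorems~\ref{thm:spectral}, \ref{thm:evolution} and \ref{thm:sharp} are proved in \S\ref{sec:LAP}, \S\ref{sec:evol} and \S\ref{sec:sharp}. In the strongly Morse--Smale case the first two do not need \S\ref{sec:hole}.

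We use the following standard facts about Lipschitz domains; see \cite{McL}. There is an extension operator bounded on all Sobolev spaces of nonnegative order, so these spaces interpolate as on $\R^2$. For $0\le\sigma<\ha$, the space $H^\sigma(\Omega)$ is the domain of $(-\Delta_\Omega)^{\sigma/2}$, and multiplication by the indicator of a half-plane is bounded on it. Finally, an $H^1_0$ solution of a strongly elliptic equation with constant coefficients and $L^2$ data is $H^2$ up to the $C^2$ part of the boundary.

\section{Dynamical setup}\label{sec:dyn}
Let $S$ be the surface obtained by gluing two copies $\Omega_\pm$ of $\overline\Omega$ along $\partial\Omega$. A function on $S$ is a pair $W=(W_+,W_-)$. We put
\[
[W]:=W_+-W_-,\qquad H^1(S):=\{W:\ W_\pm\in H^1(\Omega),\ [W]\in H^1_0(\Omega)\}.
\]
On $\Omega_\pm$ we use the coordinates $s=s_\pm$ and $y=\pm x_2$. Then
\[
dx=|ds\,dy|,\qquad\partial_s=\partial_{x_1},\qquad X:=\partial_y=\pm\partial_{x_2}-c\partial_{x_1}.
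\]
We draw the $\pm$chords in $\Omega_\pm$. The rays are then tangent to $X$, and they foliate $S$ away from the sinks and singular points.

\subsection{Morse--Smale dynamics}
Let $\Omega$ be Morse--Smale with respect to $\lambda$, and put $c_0=\lambda/\sqrt{1-\lambda^2}$. From now on $c$ ranges over a small interval $I$ around $c_0$. The sinks, singular points and closed rays of $c_0$ persist for $c\in I$, by nondegeneracy and the implicit function theorem. Constants in $\lesssim$ and $\asymp$ are uniform in $c$.

\begin{lemma}\label{lem:collar}
There are disjoint \emph{collars} in $S$, one on each side of each of these closed rays and one around each sink, containing no corner or tangency point. Each has coordinates $(\varphi,h)\in(\R/\ell\mathbb Z)\times[1,\infty)$ in which the rays are the lines $\varphi=\mathrm{const}$, and $h\to\infty$ at the closed ray or sink. For any function $W$,
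\begin{gather}
dx\lesssim h^{-2}d\varphi\,dh,\qquad|XW|^2dx\asymp|\partial_hW|^2d\varphi\,dh,\label{eq:col1}\\
|\nabla W|^2dx\lesssim(|\partial_\varphi W|^2+h^2|\partial_hW|^2)\,d\varphi\,dh\lesssim(|\nabla W|^2+h^2|XW|^2)\,dx.\label{eq:col2}
\end{gather}
\end{lemma}

\begin{proof}
Let $G$ be the return map in terms of arclength $a$, measured from a reflection point of the closed ray, or from the sink along one of its sides. It is $C^2$, and $\mu=G'(0)>0$ is different from $1$. For a sink whose sides have directions $e_1,e_2$, this holds because
\[
\mu=\frac{ds_+(e_1)\,ds_-(e_2)}{ds_+(e_2)\,ds_-(e_1)}
\]
and $e_1,e_2$ are independent. Reversing the direction of travel if necessary, assume $\mu=e^{-\ell}<1$. The product $\prod_jG'(G^ja)/\mu$ converges uniformly, so $\mathfrak a=\lim\mu^{-n}G^n$ is a $C^1$ coordinate with $\mathfrak a\circ G=\mu\mathfrak a$. Multiply it by a large constant, so that the neighborhoods below are small.

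Parameterize the ray from $a$ to $G(a)$ by $\tau\in[0,\ell]$, affinely on each chord and with equal shares for all chords. Put $\rho=e^{-\tau}\mathfrak a$. Then $|\rho|\le1$ and $\tau\in\R/\ell\mathbb Z$ are coordinates, and $\varphi:=\tau+\log|\rho|$ is constant on rays.

Near a closed ray, $(\rho,\tau)$ is a bi-Lipschitz chart, and we take $h=1/|\rho|$. On the side $\rho>0$,
\[
|d\rho\,d\tau|=h^{-2}d\varphi\,dh,\qquad\partial_\rho=h\partial_\varphi-h^2\partial_h,\qquad|XW|\asymp h|\partial_hW|,
\]
and the other side is the same. Near a sink, the distance to the vertex is comparable to $\rho$, and $(\log\rho,\tau)$ is a bi-Lipschitz chart for the metric $|dx|/\rho$. There we take $h=1-\log\rho$. The estimates follow in both cases.
\end{proof}

Let $S_0$ be the compact set left after removing the closed rays, the sinks and the open collars $\{h>1\}$. Its boundary $\Gamma=\{h=1\}$ is a finite union of circles. Rays issuing from singular points are called \emph{separatrices}. For $c=c_0$, conditions (3) and (4) say that each separatrix reaches $\Gamma$ after finitely many reflections, and that every other ray in $S_0$ does so in both directions.

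The \emph{tube} around a ray of the second kind is the union of the nearby rays, followed up to $h=3$. The tube around a singular point $p$ is formed in the same way from the rays meeting a small neighborhood of $p$. A ray that passes close to $p$ reflects at most twice near $p$, and then follows a separatrix of $p$ in each direction. So this tube is a simply connected neighborhood of the separatrices of $p$, which cut it into \emph{sectors}.

A finite chain of chords with regular endpoints depends continuously on its initial point and on $c$. By compactness, after shrinking $I$, the set $S_0$ is covered for all $c\in I$ by a fixed number of tubes with widths bounded below, and remains covered if these are slightly narrowed. Each tube stays away from all singular points except its own center. In the strongly Morse--Smale case we start the covering with the tubes around singular points and around rays through regular corners. We can then arrange that each tube contains at most one corner or tangency point.

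Let $\mathcal N\subset\Gamma$ be the finite set of ends of separatrices. The components of $\Gamma\setminus\mathcal N$ have length bounded below. Let $\iota$ be the involution of $\Gamma\setminus\mathcal N$ that exchanges the two ends of a ray in $S_0$.

Grazing points give $\iota$ square root singularities, which we remove by a change of coordinate. Fix a small $\delta_0\in(0,1)$. For each grazing point, let $\varphi_0\in\mathcal N$ be the end of the separatrix that leaves it transversally to $\partial\Omega$, and put
\begin{equation}\label{eq:xi}
\xi=\varphi_0+(\varphi-\varphi_0)|\varphi-\varphi_0|/\delta_0\qquad\text{for }|\varphi-\varphi_0|<\delta_0.
\end{equation}
Elsewhere on $\Gamma$ put $\xi=\varphi$.

\begin{lemma}\label{lem:exit}
In the coordinate $\xi$, the map $\iota$ is bi-Lipschitz on each component of $\Gamma\setminus\mathcal N$. If $U$ is locally $H^1$ on $S$, and $M$ is constant along the rays of $S_0$, then
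\[
\int_\Gamma|U\circ\iota-U|^2d\xi\lesssim\int_{S_0}|XU|^2dx,\qquad
\int_{S_0}|\partial_sM|^2dx\lesssim\int_\Gamma|\partial_\xi M|^2d\xi.
\]
\end{lemma}

\begin{proof}
View $s$ on each chord of a ray as a function of the endpoint $\xi$. At reflections away from tangency points, including those near corners, $|ds_+|\asymp|ds_-|$. At distance $a$ from a tangency point $p$, say one for $s_+$,
\[
|s_+-s_+(p)|\asymp a^2,\qquad|ds_+|\asymp a|da|,\qquad|ds_-|\asymp|da|.
\]
If $n_+(p)=0$, then $|d\xi|\asymp|da|$ at both ends of the ray, and the short $+$chord near $p$ has length $O(a)$. If $p$ is grazing, then \eqref{eq:xi} gives $|d\xi|\asymp|ds_+|\lesssim|ds_-|$ at both ends. This proves the first claim. It also shows that on every ray of $S_0$,
\[
\int_{\mathrm{ray}}|d\xi/ds|\,|dy|\lesssim1.
\]
Since $dx=|ds/d\xi|\,|d\xi\,dy|$, the first inequality follows from the Cauchy--Schwarz inequality along each ray, and the second from $\partial_sM=(d\xi/ds)\partial_\xi M$.
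\end{proof}

In the next lemma, Sobolev spaces on $\Gamma$ refer to the coordinate $\varphi$.

\begin{lemma}\label{lem:ext}
There is a linear map $\cE:L^2(\Gamma)\to L^2(S)$ such that, for $0\le\sigma<\ha$ and $W\in H^1(S)$,
\[
\|(\cE w)_\pm\|_{H^\sigma(\Omega)}\lesssim\|w\|_{H^\sigma(\Gamma)},\qquad\|W-\cE(W|_\Gamma)\|_{L^2(S)}\lesssim\|XW\|_{L^2(S)}.
\]
\end{lemma}

\begin{proof}
By a Lipschitz partition of unity on each sheet, it suffices to define $\cE$ locally. We put $\cE w(x)=w(\varphi(x))$, where $\varphi(x)$ is a point at which the ray through $x$ meets $\Gamma$.

1. In a collar, $\varphi(x)$ is the first coordinate. The second estimate is Hardy's inequality in $h$, by \eqref{eq:col1}. For the first, cut $\cE w$ with a dyadic partition of unity in $h$. By Lemma~\ref{lem:collar}, the piece with $h\asymp2^j$ has norm $O(2^{-j/2})$ as a map $L^2\to L^2$, and $O(2^{j/2})$ as a map $H^1\to H^1$. Its norm on $H^\sigma$ is therefore $O(2^{j(\sigma-1/2)})$, which is summable.

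2. Near a nonsingular point of $S_0$, follow the ray in a direction in which it meets no singular point. Then $\varphi$ is a bi-Lipschitz function of $s$. Near a singular point $p$, on the sheet $\Omega_\pm$, there are three cases.
\begin{itemize}
\item If $n_\pm(p)=1$, do the same in the direction of the separatrix.
\item If $n_\pm(p)=2$, cut the neighborhood by a line through $p$, one half of which starts outside $\overline\Omega$. On each side follow the separatrix lying on that side. The cut is harmless in $H^\sigma$ because $\sigma<\ha$.
\item If $n_\pm(p)=0$, follow the short chord to one fixed side of $p$, and then follow the separatrix. Here $|ds/d\varphi|\lesssim1$, and the short chord has length $O(|ds/d\varphi|)$.
\end{itemize}
Each map $w\mapsto w(\varphi(s))$ so obtained is bounded on $L^2$ and on $H^1$, hence on $H^\sigma$. In each case we also have $|ds/ds'|\lesssim1$, where $s'$ is the value of $s$ on any later chord of the path. The second estimate therefore follows from the Cauchy--Schwarz inequality along the path.
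\end{proof}

\subsection{Examples}\label{sec:examples}
Let $\lambda$ be nondegenerate, and suppose that each characteristic line meets $\partial\Omega$ at most twice. This holds for convex domains and for $\lambda$-simple ones. Let $\gamma^\pm$ be the involution of $\partial\Omega$ exchanging the ends of $\pm$chords, and let $b=\gamma^+\gamma^-$ be the chess billiard map. The fixed points of $b$ are exactly the sinks. The boundary points of a ray with two singular ends form a finite set invariant under $\gamma^\pm$, so they are periodic for $b$. Recall also that if $b$ has a periodic point, then all periodic points have the same period and every orbit approaches a periodic one.

\emph{No sink.} Suppose $b$ has periodic points, all hyperbolic and none a corner. A tangency point $p=\gamma^\pm p$ cannot have a period $n$, since $\gamma^\pm b^n\gamma^\pm=b^{-n}$ would give $(b^n)'(p)=1$. Hence $\Omega$ is Morse--Smale, whatever its corners are. In \cite{DWZ,Li} every corner is singular, so those domains are strongly Morse--Smale.

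\emph{At least one sink.} Then the sinks are the only periodic points, and $\Omega$ is automatically Morse--Smale. In a triangle the four extrema of $s_\pm$ are attained at three vertices, so there is a sink whenever no side is characteristic. Thus for every triangle, the spectrum of $P$ is purely absolutely continuous outside a set of at most five points. The trapezoid with vertices $(0,0)$, $(l+l',0)$, $(l,1)$, $(0,1)$ has a sink whenever $c<l'$. It is Morse--Smale for almost every $c>l'$ by \cite{LBC}; see \cite[\S2.2]{Li}.

\emph{Nonconvex domains.} Now let $\Omega$ have any number of holes and reentrant corners, but suppose all its boundary slopes are less than $1/c$ in absolute value. Then $x_1$ is strictly monotone along rays, so conditions (1)--(3) hold. Thus $\Omega$ is Morse--Smale unless a ray joins two distinct singular corners.

\section{A conjugate vector field}\label{sec:field}
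A vector field $T$ on $\Omega$ corresponds to the function $v$ on $S$ given by $v_\pm=ds_\pm(T)$. Put $S_1=S_0\cup\{h\le2\}$. Let $d(x)$ be the Euclidean distance from $x$ to the union of the closed rays, with $d=1$ if there are none.

\begin{proposition}\label{prop:field}
For each $c\in I$ there is a continuous real vector field $T$ on $\overline\Omega$, tangent to $\partial\Omega$ and in $W^{1,q}$ for all $q<\infty$, such that
\begin{enumerate}
\item $|T|\lesssim1$, and $|T|\lesssim\varrho\log(1/\varrho)$ at small distance $\varrho$ from a corner;
\item $|Xv-1|\lesssim\mathbf 1_{S_1}$, and $Xv=1$ everywhere in the strongly Morse--Smale case;
\item $|\partial_sv_+-\partial_sv_-|\lesssim\log(2+1/d)$ in $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let primes denote derivatives in arclength along $\partial\Omega$. Tangency means that $v_\pm=s_\pm'k$ on $\partial\Omega$ for a single function $k$. Call $v$ a \emph{solution} if it satisfies this condition and $Xv=1$. Along a chord from $a_0$ to $a_1$, a solution satisfies
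\begin{equation}\label{eq:transport}
s'(a_1)k(a_1)-s'(a_0)k(a_0)=y(a_1)-y(a_0).
\end{equation}
So it is determined along a ray by its value at one point. Lipschitz data remain Lipschitz under finitely many reflections away from corners and tangency points. Solutions can be combined by a partition of unity that is constant along rays.

2. In the strongly Morse--Smale case we construct a Lipschitz solution in each tube. By Step 1 we need only do so near a corner or tangency point $p$ of the tube.
\begin{itemize}
\item At a tangency point for $s_+$, take $v_+=y-y(p)$. Then $k=(y-y(p))/s_+'$ is Lipschitz, since $s_+'$ is $C^2$ with a simple zero. This determines $v_-$.
\item At a corner with $n_+,n_-\ge1$, take $k=0$. On chords that pass $p$ without meeting $\partial\Omega$ nearby, take $v=y-y(p)$.
\item At a corner with $n_+=0$, take $k=0$ on one side. Equation \eqref{eq:transport} on the short chords gives a Lipschitz $k$ on the other side, vanishing at $p$. This determines $v_-$.
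\end{itemize}
The remaining cases are obtained by exchanging signs. Each tube carries a Lipschitz cutoff that is constant along rays and equals $1$ on a narrower tube. Normalizing these cutoffs, we glue the solutions into one that is Lipschitz on $S_1$ and vanishes at the corners there. Continue it along the rays through the collars.

In the general case, choose in each collar any Lipschitz $k$ on a fundamental interval of the return map, with end values compatible with \eqref{eq:transport}. Multiply the resulting solution by a cutoff in $h$ that vanishes near $h=1$ and equals $1$ for $h\ge2$. Put $v=0$ on $S_0$.

3. It remains to estimate a solution deep in a collar. Let $G$ and $\mu<1$ be as in Lemma~\ref{lem:collar}. Composing \eqref{eq:transport} over one turn gives
\[
k(G(a))=G'(a)k(a)+j(a),
\]
where $j$ is $C^1$, and $j(0)=0$ at a sink. Put $k_*=j(0)/(1-\mu)$. Then $k(G(a))-k_*=G'(a)(k(a)-k_*)+O(|a|)$. For $a$ in a fundamental interval we have $(G^n)'(a)\asymp|G^n(a)|\asymp\mu^n$, and therefore
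\begin{equation}\label{eq:k}
|k(G^n(a))-k_*|\lesssim(1+n)\mu^n.
\end{equation}
Hence $v$ is bounded and extends continuously across the closed rays, and (1) holds at the sinks.

4. The derivative $\partial_sv$ is constant along chords. Differentiating $v_\pm=s_\pm'k$ along $\partial\Omega$ gives its jump at a reflection:
\[
\partial_sv_+-\partial_sv_-=\Big(\frac{s_+''}{s_+'}-\frac{s_-''}{s_-'}\Big)k-x_2'\Big(\frac1{s_+'}+\frac1{s_-'}\Big).
\]
So $|\partial_sv|\lesssim1+n$ on the $n$th turn. This gives $T\in W^{1,q}$, and proves (3) away from the sinks. Near a sink, \eqref{eq:k} shows that the jump on each side is a constant plus $O((1+n)\mu^n)$. At distance $\varrho$ from the vertex $n=\ell^{-1}\log(1/\varrho)+O(1)$. Hence $\partial_sv_\pm=C_0\log\varrho+O(1)$, with the same constant $C_0$ on both sheets. This proves (3).
\end{proof}

\section{Estimates at complex frequencies}\label{sec:est}
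\subsection{Elliptic boundary value problem}
Let $\zeta=c+i\eps$ with $\eps>0$ small. An unmarked norm is an $L^2$ norm. The symmetric bilinear form
\[
Q(u,w)=\int_\Omega\zeta\,\partial_{x_1}u\,\partial_{x_1}w-\zeta^{-1}\partial_{x_2}u\,\partial_{x_2}w
\]
satisfies $\Im Q(u,\bar u)\asymp\eps\|\nabla u\|^2$. So for $f\in H^{-1}$ there is a unique $u_f=R(\zeta)f\in H^1_0$ with $Q(u_f,w)=\langle w,f\rangle$ for all $w\in H^1_0$, and
\begin{equation}\label{eq:trivial}
\|\nabla u_f\|\lesssim\eps^{-1}\|f\|_{H^{-1}}.
\end{equation}
The operator $R(\zeta)$ is symmetric and holomorphic in $\zeta$, and
\begin{equation}\label{eq:change}
R(\zeta)=\omega\sqrt{1-\omega^2}\,\cR(\omega)\qquad\text{for }\zeta=\omega/\sqrt{1-\omega^2}.
\end{equation}

On the sheet $\Omega_\pm$ define
\[
z_\pm=s+i\eps y,\qquad L_\pm=X-i\eps\partial_s=\pm\partial_{x_2}-\zeta\partial_{x_1},\qquad\Psi_{f,\pm}=\pm\zeta^{-1}L_\mp u_f,
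\]
and put $N(f)=\eps^{1/2}\|\Psi_f\|_{L^2(S)}\asymp\eps^{1/2}\|\nabla u_f\|$. The following identities use no dynamical assumption:
\begin{gather}
\Psi_{f,+}dz_+-\Psi_{f,-}dz_-=-2\,du_f,\qquad L_\pm\Psi_{f,\pm}=\mp f,\label{eq:id1}\\
\int_S\Psi_f\,LW=\langle[W],f\rangle\qquad\text{for }W\in H^1(S),\label{eq:id2}\\
N(f)^2=-2\Im\langle u_f,f\rangle\qquad\text{for real }f,\label{eq:id3}\\
\langle R'(\zeta)f,g\rangle=-\tfrac12\int_S\Psi_f\Psi_g.\label{eq:id4}
\end{gather}
The first line is a direct computation. For \eqref{eq:id2}, note that $\int_\Omega du\wedge dw=0$ if $u\in H^1_0$ and $w\in H^1$, so that $\int_\Omega L_\mp u\,L_\pm w=\zeta Q(u,w)$. Identity \eqref{eq:id3} is the imaginary part of $Q(u_f,\bar u_f)=\langle\bar u_f,f\rangle$. Differentiating the equation in $\zeta$ gives $\langle R'f,g\rangle=-(\partial_\zeta Q)(u_f,u_g)$, which is \eqref{eq:id4}.

\begin{lemma}\label{lem:H2}
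Let $\chi\in C^\infty(\overline\Omega)$ vanish near the corners and near the tangency points of all $c\in I$. Then $\|\chi u_f\|_{H^2}\lesssim\eps^{-1}(\|f\|+\|\nabla u_f\|)$ for $f\in L^2$.
\end{lemma}

\begin{proof}
The function $w=\chi u_f$ is in $H^2$ and satisfies $\|L_+L_-w\|\lesssim\|f\|+\|\nabla u_f\|$. If $Z$ is a $C^2$ vector field tangent to $\partial\Omega$, then $Zw\in H^1_0$, and $L_+L_-Zw$ obeys the same bound in $H^{-1}$. Apply \eqref{eq:trivial} to $Zw$. The second normal derivative is recovered from the equation, since $\partial\Omega$ is noncharacteristic on the support of $\chi$.
\end{proof}

\subsection{The commutator estimate}
\begin{proposition}\label{prop:comm}
For $f,g\in L^2$,
\[
|\langle R'(\zeta)f,g\rangle|\lesssim\eps^{-\ha}\big(\|f\|N(g)+\|g\|N(f)\big)+\log(1/\eps)N(f)N(g)+\int_{S_1}|\Psi_f\Psi_g|.
\]
In the strongly Morse--Smale case the last term can be omitted.
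\end{proposition}

\begin{proof}
1. We first prove an identity of Rellich type. Let $T$ be as in Proposition~\ref{prop:field}, and put $V_\pm=dz_\pm(T)$. By \eqref{eq:id1},
\[
\sum_\pm L_\pm(V_\pm\Psi_{f,\pm}\Psi_{g,\pm})=\sum_\pm(L_\pm V_\pm)\Psi_{f,\pm}\Psi_{g,\pm}+2(f\,Tu_g+g\,Tu_f).
\]
Away from the corners $u_f,u_g\in H^2$, so the divergence theorem applies. If $\mathbf t$ is the unit tangent and $T=k\mathbf t$ on $\partial\Omega$, the boundary flux is, up to sign,
\[
k\sum_\pm\pm\,dz_\pm(\mathbf t)^2\,\Psi_{f,\pm}\Psi_{g,\pm}.
\]
It vanishes by \eqref{eq:id1}, because $du_f(\mathbf t)=du_g(\mathbf t)=0$.

Cutting off at distance $2^{-n}$ from the corners produces an error $O(na_n)$, where $a_n$ is the integral of $|\nabla u_f||\nabla u_g|$ over the corresponding dyadic annuli. Since $\sum a_n<\infty$, this error tends to zero along a subsequence. Together with \eqref{eq:id4} we obtain
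\begin{equation}\label{eq:rellich}
\langle R'(\zeta)f,g\rangle=\int_\Omega(f\,Tu_g+g\,Tu_f)-\ha\int_S(1-LV)\Psi_f\Psi_g.
\end{equation}

2. We have $V_\pm=v_\pm\pm i\eps(v_+-v_-)/2c$. The vector fields $X$ of the two sheets add up to $-2c\partial_s$, so
\[
L_\pm V_\pm=Xv_\pm+O\big(\eps(|Xv_+|+|Xv_-|+|\partial_sv_+-\partial_sv_-|)\big).
\]
Hence $|1-LV|\lesssim\mathbf 1_{S_1}+\eps\log(2+1/d)$, without the first term in the strong case. On $\{d<\eps^8\}$ the logarithm has $L^4$ norm $O(\eps)$. Using Lemma~\ref{lem:H2} and $H^1\subset L^4$ on that set, we get
\[
\|\log(2+1/d)\nabla u_f\|\lesssim\log(1/\eps)\|\nabla u_f\|+\|f\|.
\]
Insert these bounds and $|T|\lesssim1$ into \eqref{eq:rellich}.
\end{proof}

\subsection{Energy away from closed rays and sinks}\label{sec:hole}
We now estimate the last term in Proposition~\ref{prop:comm}. For real functions on $S$, put
\[
\cD(U,W)=\int_S\eps\,\partial_sU\,\partial_sW+\eps^{-1}XU\,XW.
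\]
Write $\cD(U)=\cD(U,U)$, and $\cD(U;A)$ for the same integral over a subset $A$. In the collars let $\eta=\eps(h-1)$. By Lemma~\ref{lem:collar}, on $\{\eta\le1\}$ the density of $\cD(U)$ is comparable to $|\nabla_{\varphi,\eta}U|^2d\varphi\,d\eta$, uniformly in $\eps$.

\begin{lemma}\label{lem:embed}
Let $\eps\le\eta_0\le1$ and $0<\beta\le\ha$. If $W\in H^1(S)$ vanishes outside $S_0\cup\{\eta\le\eta_0\}$, then $\|W_\pm\|_{H^{\ha-\beta}}\lesssim\eta_0^\beta\,\cD(W)^{1/2}$.
\end{lemma}

\begin{proof}
Assume $\cD(W)=1$ and put $\sigma=\ha-\beta$. The trace $w=W|_\Gamma$ satisfies $\|w\|\lesssim\eta_0^{1/2}$ and $\|w\|_{H^{1/2}}\lesssim1$, hence $\|w\|_{H^\sigma}\lesssim\eta_0^\beta$. Lemma~\ref{lem:ext} gives $\|W-\cE w\|\lesssim\eps^{1/2}$, and we have $\|W\|_{H^1}\lesssim\eps^{-1/2}$. On each sheet, extend to $\R^2$ and split at frequency $1/\eps$. This gives
\[
\|W\|_{H^\sigma}\lesssim\eps^{-\sigma}\|W-\cE w\|+\|\cE w\|_{H^\sigma}+\eps^{1-\sigma}\|W\|_{H^1}\lesssim\eps^\beta+\eta_0^\beta.\qedhere
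\]
\end{proof}

We extend \eqref{eq:xi} to $\{\eta\le1\}$. In each half disc $|Z|<\delta_0$, where $Z=\varphi-\varphi_0+i\eta$, put $\xi+iY=\varphi_0+Z|Z|/\delta_0$. Elsewhere put $\xi+iY=\varphi+i\eta$. This map is $2$-quasiconformal, so the density of $\cD(U)$ is also comparable to $|\nabla_{\xi,Y}U|^2d\xi\,dY$. Moreover $\eta^2\le Y\le\eta$. Define
\[
S(\theta)=S_0\cup\{Y\le\theta\},\qquad\text{so that }S_1\subset S(\eps).
\]

\begin{proposition}\label{prop:hole}
There are $\beta_1\in(0,\ha]$ and $\theta_0>0$ such that, for $0<\beta\le\beta_1$, real $f\in H^{-\ha+\beta}$ and $\eps\le\theta\le\theta_0$,
\[
\eps\int_{S(\theta)}|\Psi_f|^2\lesssim\theta^\beta\big(N(f)^2+\|f\|_{H^{-\ha+\beta}}^2\big).
\]
\end{proposition}

\begin{proof}
1. Consider the real form $\alpha=\Im(\Psi_f\,dz)=\Im\Psi_f\,ds+\eps\Re\Psi_f\,dy$. By \eqref{eq:id1} it is closed on each sheet, and $\alpha_+-\alpha_-=-2\,d\Im u_f$. So locally on $S$ it has a primitive $U\in H^1$ with $[U]=-2\Im u_f$. The density of $\cD(U)$ is $\eps|\Psi_f|^2$, and the real part of \eqref{eq:id2} reads
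\begin{equation}\label{eq:weak}
\cD(U,W)=\langle[W],f\rangle\qquad\text{for real }W\in H^1(S).
\end{equation}
If $\Omega$ has holes, $U$ may be multivalued, with branches differing by constants. We always continue it along rays in $S_0$ and along the lines $\xi=\mathrm{const}$ in the collars. All differences and derivatives below are then single-valued.

2. Put $E=\cD(U;S(2\theta))$ and $E'=\cD(U;S(2\theta)\setminus S(\theta))$. Let $U^\theta(\xi)$ be the average of $U(\xi,Y)$ over $\theta<Y<2\theta$. With norms on $\Gamma$ taken in $L^2(d\xi)$,
\[
\theta\|\partial_\xi U^\theta\|_\Gamma^2\lesssim E',\qquad\|U^\theta-U\|_\Gamma^2\lesssim\theta E,\qquad\iint_{\theta<Y<2\theta}|U-U^\theta|^2d\xi\,dY\lesssim\theta^2E'.
\]
Let $w=\ha(U^\theta\circ\iota-U^\theta)$. Since $\eps\le\theta$, Lemma~\ref{lem:exit} gives $\|w\|_\Gamma^2\lesssim\theta E$ and $\theta\|\partial_\xi w\|_{\Gamma\setminus\mathcal N}^2\lesssim E'$. The one-dimensional Sobolev inequality then gives
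\[
\|w\|_{L^\infty}^2\lesssim\kappa^2:=(EE')^{1/2}+\theta E.
\]

The function $U^\theta+w$ is $\iota$-invariant, but may jump at $\mathcal N$. Fix a branch of $U$ on the tube around a singular point. In each sector, $U^\theta+w$ has a single limit at the separatrices. The limits in adjacent sectors differ by at most $2\|w\|_{L^\infty}$, because $U^\theta$ is continuous. Each sector meets $\Gamma$ in two arcs exchanged by $\iota$. On one of them, with endpoint $\xi_0\in\mathcal N$, take the function $(1-|\xi-\xi_0|/\theta)_+$, and on the other take its pullback by $\iota$. Adding $O(\kappa)$ multiples of these functions makes all the limits equal. We obtain a continuous $\iota$-invariant $M$ with
\[
\theta\|\partial_\xi M\|_\Gamma^2\lesssim\kappa^2,\qquad\|M-U^\theta\|_\Gamma^2\lesssim\theta E.
\]

Extend $M$ to be constant along rays in $S_0$ and independent of $Y$ in the collars. It is continuous, and locally $H^1$ in the interior of each sheet. By Lemma~\ref{lem:exit} and the bounds above,
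\begin{equation}\label{eq:M}
\cD(M;S(2\theta))\lesssim\kappa^2\lesssim E,\qquad\iint_{\theta<Y<2\theta}|U-M|^2d\xi\,dY\lesssim\theta^2E.
\end{equation}

3. Let $\chi$ equal $1$ on $S(\theta)$, vanish outside $S(2\theta)$, and be affine in $Y$ in between. Then $W=\chi(U-M)$ lies in $H^1(S)$, and $\cD(W)\lesssim E$ by \eqref{eq:M}. It vanishes where $\eta\ge(2\theta)^{1/2}$, so Lemma~\ref{lem:embed} bounds the right side of \eqref{eq:weak}. Expanding the left side and using \eqref{eq:M}, we get
\[
E-E'\le C\kappa E^{1/2}+C(EE')^{1/2}+C_\beta\theta^{\beta/2}\|f\|_{H^{-\ha+\beta}}E^{1/2}.
\]
Here $\kappa E^{1/2}\le E^{3/4}E'^{1/4}+\theta^{1/2}E$. For small $\theta_0$, Young's inequality gives $E\le C_1E'+C_\beta\theta^\beta\|f\|^2_{H^{-1/2+\beta}}$, with $C_1>1$ independent of $\beta$. That is,
\[
\cD(U;S(\theta))\le(1-C_1^{-1})\,\cD(U;S(2\theta))+C_\beta\theta^\beta\|f\|^2_{H^{-\ha+\beta}}.
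\]
Choose $\beta_1$ with $2^{-\beta_1}>1-C_1^{-1}$ and iterate, using $\cD(U)=N(f)^2$.
\end{proof}

\section{Limiting absorption principle}\label{sec:LAP}
\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
1. Take $\beta_0=\ha$ in the strongly Morse--Smale case and $\beta_0=\beta_1$ otherwise. Let $0<\beta\le\beta_0$ and $\sigma=\ha-\beta$. By Propositions~\ref{prop:comm} and~\ref{prop:hole}, for real $f,g\in L^2$,
\begin{equation}\label{eq:key}
\begin{split}
|\langle R'(\zeta)f,g\rangle|\lesssim{}&\eps^{-\ha}\big(\|f\|N(g)+\|g\|N(f)\big)\\
&+\eps^{\beta-1}\big(N(f)+\|f\|_{H^{-\sigma}}\big)\big(N(g)+\|g\|_{H^{-\sigma}}\big).
\end{split}
\end{equation}

2. Now let $f$ be real with $\|f\|_{H^{-\sigma}}\le1$, and put $f_\eps=e^{\eps^2\Delta_\Omega}f$. By the spectral theorem for $\Delta_\Omega$,
\[
\|f_\eps\|_{H^{-\sigma}}\lesssim1,\qquad\|f_\eps\|+\|\partial_\eps f_\eps\|_{H^{-1}}\lesssim\eps^{-\sigma},\qquad\|f-f_\eps\|_{H^{-1}}\lesssim\eps^{1-\sigma}.
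\]
Let $F(\eps)=\langle R(c+i\eps)f_\eps,f_\eps\rangle$. By \eqref{eq:id3}, $N(f_\eps)^2\le2|F|$. Since $\sigma+\ha=1-\beta$, estimate \eqref{eq:key} gives
\[
|F'|\le|\langle R'f_\eps,f_\eps\rangle|+2|\langle Rf_\eps,\partial_\eps f_\eps\rangle|\lesssim\eps^{\beta-1}(1+|F|).
\]
At a fixed positive $\eps$, $F$ is bounded by \eqref{eq:trivial}. As $\eps^{\beta-1}$ is integrable, Gr\"onwall's inequality shows that $F$ stays bounded as $\eps\to0$. Using \eqref{eq:trivial} again,
\begin{equation}\label{eq:N}
N(f_\eps)\lesssim1,\qquad N(f-f_\eps)\lesssim\eps^{-\ha}\|f-f_\eps\|_{H^{-1}}\lesssim\eps^\beta,\qquad N(f)\lesssim1.
\end{equation}

3. Let $g$ satisfy the same assumptions as $f$. By \eqref{eq:key} and \eqref{eq:N}, $|\langle R'f_\eps,g_\eps\rangle|\lesssim\eps^{\beta-1}$. By \eqref{eq:id4} and \eqref{eq:N},
\[
|\langle R'f,g\rangle-\langle R'f_\eps,g_\eps\rangle|\lesssim\eps^{-1}\big(N(f-f_\eps)N(g)+N(f_\eps)N(g-g_\eps)\big)\lesssim\eps^{\beta-1}.
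\]
So $\|R'(\zeta)\|_{H^{-\sigma}\to H^\sigma}\lesssim\eps^{\beta-1}$, and by integration $R(\zeta)$ is bounded in the same norm. Now \eqref{eq:change} and complex conjugation give \eqref{eq:LAP}, which is trivial when $|\Im\omega|$ is bounded below.

Integrating \eqref{eq:LAP} vertically gives the limits $\cR(\nu\pm i0)$. Integrating from $\nu$ to $\nu'$ along three sides of a square gives the H\"older bound. By Stone's formula, the spectral measure of each $f\in L^2$ is absolutely continuous on $\{\nu^2:\nu\in J\}$, and $L^2$ is dense in $H^{-1}$.
\end{proof}

\section{Evolution problem}\label{sec:evol}
Give $H^1_0$ the norm $\|\nabla u\|$. Put $B=(\Delta_\Omega^{-1}\partial_{x_2}^2)^{1/2}$ and $f_0=\Delta_\Omega^{-1}f$. The solution of \eqref{eq:waves} and its Laplace transform are
\begin{equation}\label{eq:sol}
u(t)=\frac{\cos\lambda t-\cos tB}{B^2-\lambda^2}f_0,\qquad
\hat u(\omega):=\int_0^\infty e^{-i\omega t}u(t)\,dt=\frac{i\omega}{\lambda^2-\omega^2}\cR(\omega)f,
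\end{equation}
for $\Im\omega<0$. Here $\cR(\omega)f=(B^2-\omega^2)^{-1}f_0$. Let $m$ be the spectral measure of $B$ for $f_0$. If $f$ is as in Theorem~\ref{thm:evolution}, then by Theorem~\ref{thm:spectral} this measure has on $J$ the $\delta$-H\"older density
\begin{equation}\label{eq:density}
m'(\tau)=\frac{2\tau}\pi\Im\langle\cR(\tau-i0)f,f\rangle.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:evolution}]
1. For bounded $t$ take $r=u$. For large $t$, invert the Laplace transform on the line $\omega=\nu-i/t$. Fix a real $\chi\in C_c^\infty(J)$ equal to $1$ near $\lambda$, and put
\[
r(t)=\frac1{2\pi}\int\big(1-\chi(\nu)-\chi(-\nu)\big)e^{i\omega t}\hat u(\omega)\,d\nu.
\]
The function $(1-\chi(\nu)-\chi(-\nu))/(\lambda^2-\omega^2)$ is bounded in $H^1(\R_\nu)$ uniformly in $t$, so its inverse Fourier transform is bounded in $L^1$. The remaining factor $i\omega\cR(\omega)f$ is the Fourier transform of the bounded function $t'\mapsto\mathbf 1_{t'>0}\,e^{-t'/t}\cos(t'B)f_0$. Hence $\|r(t)\|_{H^1_0}\lesssim1$. Since $u$ is real,
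\begin{equation}\label{eq:main}
u(t)-r(t)=\Re\frac1{2\pi i}\int\frac{\chi(\nu)e^{i\omega t}}{\omega-\lambda}\Phi(\omega)\,d\nu,\qquad\Phi(\omega):=\frac{2\omega}{\omega+\lambda}\cR(\omega)f.
\end{equation}

2. Put $\Phi_0=\Phi(\lambda-i/t)$. By Theorem~\ref{thm:spectral}, $\|\Phi_0-u_+\|_{H^{1/2-\beta}}\lesssim t^{-\beta}$. The residue theorem and an integration by parts give
\[
\frac1{2\pi i}\int\frac{\chi(\nu)e^{i\omega t}}{\omega-\lambda}\,d\nu=e^{i\lambda t}+O(1/t).
\]
It remains to bound the integral in \eqref{eq:main} with $\Phi-\Phi_0$ in place of $\Phi$.

Write $\chi=\sum_{j\ge0}\chi_j$, where $|\omega-\lambda|\asymp2^j/t$ on the support of $\chi_j$, $|\chi_j|\lesssim1$, and $|\chi_j'|\lesssim2^{-j}t$. Put
\[
K_j=\int\frac{\chi_j(\nu)e^{i\omega t}}{\omega-\lambda}\big(\Phi(\omega)-\Phi_0\big)\,d\nu.
\]
In $H^{1/2-\delta}$, both $\Phi'(\omega)$ and $(\Phi(\omega)-\Phi_0)/(\omega-\lambda)$ are $O(t^{1-\delta})$ by \eqref{eq:LAP}. One integration by parts gives
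\begin{equation}\label{eq:K1}
\|K_j\|_{H^{\ha-\delta}}\lesssim t^{-\delta}.
\end{equation}

3. We also need an energy bound for $K_j$. Note that
\[
\Phi(\omega)=(\omega+\lambda)^{-1}\big((B-\omega)^{-1}-(B+\omega)^{-1}\big)f_0.
\]
The measure $m$ has bounded density near the support of $\chi$, and convolution with $(\nu+i/t)^{-1}$ is uniformly bounded on $L^2(\R)$. So the spectral theorem gives
\[
\|\Phi_0\|_{H^1_0}\lesssim t^{1/2},\qquad\Big\|\int a(\nu)\Phi(\nu-i/t)\,d\nu\Big\|_{H^1_0}\lesssim\|a\|_{L^2(\R)}
\]
for $a$ supported in the support of $\chi$. For $a=\chi_je^{i\omega t}/(\omega-\lambda)$ we have $\|a\|\lesssim2^{-j/2}t^{1/2}$, and integration by parts gives $|\int a|\lesssim2^{-j}$. Therefore
\begin{equation}\label{eq:K2}
\|K_j\|_{H^1_0}\lesssim2^{-j/2}t^{1/2}.
\end{equation}
Interpolating \eqref{eq:K1} and \eqref{eq:K2} with parameter $\vartheta=(\delta-\beta)/(\delta+\ha)>0$ yields
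\[
\|K_j\|_{H^{\ha-\beta}}\lesssim2^{-j\vartheta/2}t^{-\beta}.
\]
Summing over $j$ proves \eqref{eq:rate}.

4. By \eqref{eq:sol},
\[
\|\nabla u(t)\|^2=\int\frac{4\sin^2\frac{(\tau+\lambda)t}2\,\sin^2\frac{(\tau-\lambda)t}2}{(\tau-\lambda)^2}\,\frac{dm(\tau)}{(\tau+\lambda)^2}.
\]
Replacing $dm(\tau)/(\tau+\lambda)^2$ by $m'(\lambda)\,d\tau/4\lambda^2$ on $\R$ changes this by $O(t^{1-\delta})$. The resulting integral is
\[
\frac{m'(\lambda)\,t}{\lambda^2}\int_\R\sin^2\Big(\lambda t+\frac x2\Big)\frac{\sin^2(x/2)}{x^2}\,dx=\frac{\pi m'(\lambda)\,t}{4\lambda^2}.
\]
With \eqref{eq:density} this proves \eqref{eq:growth}.
\end{proof}

\section{Optimality}\label{sec:sharp}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
1. Take $c=c_0$. Let $\psi$ be a nonconstant Lipschitz cutoff of a tube without singular points, constant along rays, and extend it along the rays through the collars. Then $[\psi]\ne0$, since otherwise $\psi_+=\psi_-$ would be constant in both characteristic directions.

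Let $W=\psi$ on $S_0$ and $W=(1-\eta)_+\psi$ in the collars. Then $\cD(W)\lesssim1$, so \eqref{eq:weak} gives $|\langle[W],f\rangle|\lesssim N(f)$. Letting $\eps\to0$ and using \eqref{eq:id3}, we obtain
\[
|\langle[\psi],f\rangle|^2\lesssim\Im\langle u_+,f\rangle.
\]
This proves the first claim.

2. Assume there are no sinks and $\Im\langle u_+,f\rangle>0$. By \eqref{eq:sol},
\[
\Phi(\lambda-i\eps)=2\eps\int_0^\infty e^{-\eps t-i\lambda t}u(t)\,dt.
\]
Put $w_\eps=\Phi(\lambda-i\eps)-\Phi(\lambda-4i\eps)$. If \eqref{eq:lower} fails, then $w_\eps$ is the sum of a term that is $O(1)$ in $H^1$ and a term that is $o(\eps^\beta)$ in $H^{1/2-\beta}$.

On the other hand, $\eps\|\nabla\Phi(\lambda-i\eps)\|^2$ has a positive limit by \eqref{eq:density}, so $\|\nabla w_\eps\|\gtrsim\eps^{-1/2}$. Take $\chi$ as in Lemma~\ref{lem:H2}, equal to $1$ near the closed rays. As there are no sinks, both copies of the support of $1-\chi$ lie in $S(C\eps)$. Proposition~\ref{prop:hole}, \eqref{eq:N} and Lemma~\ref{lem:H2} therefore give
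\[
\|\chi w_\eps\|_{H^1}\gtrsim\eps^{-1/2},\qquad\|\chi w_\eps\|_{H^2}\lesssim\eps^{-3/2}.
\]
Extend $\chi w_\eps$ to $\R^2$ and split it at frequency $A/\eps$. We get
\[
\eps^{-1/2}\lesssim A^{-1}\eps^{-1/2}+O(1)+(A/\eps)^{\ha+\beta}\,o(\eps^\beta).
\]
This is false if $A$ is large and $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
1. Take $c=\lambda/\sqrt{1-\lambda^2}$. The surface $S$ is a sphere, so the closed ray $\gamma$ divides it into two components $D_1,D_2$, corresponding to $\mu_1,\mu_2$. The function $\varpi=[\mathbf 1_{D_1}]=-[\mathbf 1_{D_2}]$ jumps across the chords of $\gamma$. So we can choose a real $f\in C_c^\infty(\Omega)$ with $\langle\varpi,f\rangle\ne0$.

Suppose that $u(t)$ is bounded as a family of distributions. By \eqref{eq:sol}, \eqref{eq:change} and conjugation, so is $u_f=R(c+i\eps)f$ as $\eps\to0$. By \eqref{eq:id3}, $\|\Psi_f\|\lesssim\eps^{-1/2}$.

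Let $G$ be the return map. Parameterize each turn of the nearby rays by $\tau\in[0,1]$, as in Lemma~\ref{lem:collar}, and put $\rho=a+\tau(G(a)-a)$. This is a Lipschitz function near $\gamma$. It satisfies $|X\rho|\lesssim|G(a)-a|$, and $|\rho|$ is comparable to the distance from $\gamma$.

2. Suppose one of the derivatives equals $1$, say $\mu_1$. Then $|X\rho|\lesssim\rho^2$ in $D_1$. Let $W=0$ on $D_2$. On $D_1$ let $W=\min(|\rho|/\sqrt\eps,1)$ near $\gamma$, and $W=1$ elsewhere. Then $\|LW\|\lesssim\eps^{3/4}$, so \eqref{eq:id2} gives $|\langle[W],f\rangle|\lesssim\eps^{1/4}$. But $[W]\to\varpi$ in $L^2$, a contradiction.

3. Suppose $\mu_1\ne\mu_2$ and neither equals $1$. On $\Omega_+$ take a smooth $q=q_1(s)q_2(y)$, supported near an interior point of a $+$chord of $\gamma$, with $q_1=1$ near that chord and $\int q_2=1$. Orient the nearby rays so that $y$ increases on this chord. This may replace both $\mu_i$ by their inverses.

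On each side of $\gamma$ solve $XW_0=q$, starting from the value zero outside a small neighborhood of $\gamma$ and integrating along the rays toward $\gamma$. All but boundedly many turns change $W_0$ by exactly $1$ if $\mu_i<1$, and by exactly $-1$ if $\mu_i>1$. So near $\gamma$, in $D_i$,
\[
W_0=\frac{\log|\rho|}{\log\mu_i}+O(1),\qquad|\nabla W_0|\lesssim|\rho|^{-1}.
\]
Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. On $D_i$ put
\[
W=\chi(|\rho|/\eps)\Big(W_0-\frac{\log\eps}{\log\mu_i}\Big),
\]
where the cutoff is taken to be $1$ away from $\gamma$. The expression in parentheses is bounded where $\eps\le|\rho|\le2\eps$, and $|X\rho|\lesssim|\rho|$. Hence $\|XW-q\|\lesssim\eps^{1/2}$ and $\|\partial_sW\|\lesssim\eps^{-1/2}$, so that $\|LW-q\|\lesssim\eps^{1/2}$. By \eqref{eq:id2},
\[
\langle[W],f\rangle=\int_{\Omega_+}\Psi_f\,q+O(1)=-\zeta^{-1}\langle u_f,L_-q\rangle+O(1)=O(1).
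\]
But $W_0$ is integrable, so the definition of $W$ gives
\[
\langle[W],f\rangle=\Big(\frac1{\log\mu_1}-\frac1{\log\mu_2}\Big)\langle\varpi,f\rangle\log\frac1\eps+O(1).
\]
This is again a contradiction.
\end{proof}

\end{document}
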